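\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\title{Refined almost isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Donaldson proposed to sharpen the Tian-Zelditch almost isometry for Calabi-Yau metrics by means of \textit{refined approximations}. He asked whether at large level these exist, are unique, and converge rapidly. We prove that all three statements hold if indefinite Hermitian forms are admitted, and that existence is false as originally formulated: on a quintic threefold close to the conifold, no projective embedding of large level is refined. For these threefolds we also find the order of magnitude of the best exponential rate of almost isometry.
\end{abstract}

\section{Introduction}

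Let $M$ be a connected $n$-dimensional complex projective manifold, $A\to M$ an ample line bundle, and $h$ an Hermitian metric on $A$ with curvature $-2\pi i\,\omega$, where $\omega$ is K\"ahler. The almost isometry theorem \cite{tian}, \cite{z} says that the Kodaira embeddings satisfy $k^{-1}\varphi_k^*\omega_{FS}\to\omega$. Paoletti \cite{p} found an analogue for the states attached in \cite{bpu} to Bohr-Sommerfeld Lagrangian submanifolds. The original theorem is itself a statement about such a state, for the diagonal of $M\times\overline M$ is a Bohr-Sommerfeld Lagrangian, quantized by the Szeg\"o kernel. We shall use this point of view to study the best possible almost isometries.

Given a basis $(s_i)$ of $H^0(M,A^{\otimes k})$, let $V_k$ be the space of the functions
$$B=\sum_{i,j}H_{ij}\,h^k(s_i,s_j),\qquad H\ \mbox{an Hermitian matrix}.$$
The function $B$ determines $H$. If $B>0$, set $\omega_B=\omega+k^{-1}dd^c\log B$, where $dd^c=\frac{i}{2\pi}\partial\overline\partial$. This form depends on $H$ and not on $h$. When it is K\"ahler, we call it an \textit{algebraic metric of level $k$}. It is \textit{projective} if $H\ge0$, and \textit{indefinite} otherwise. Thus a projective metric has the form $k^{-1}\varphi^*\omega_{FS}$, with $\varphi:M\to\mathbb P^m$ holomorphic. Set
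$$e_k=\min_{B\in V_k}\|B-1\|_{\mathcal C^0},\qquad
d_k=\inf\big\{\|\omega_B-\omega\|_{\mathcal C^0}:\ B\in V_k,\ B>0,\ H\ge0\big\}.$$

By Yau's theorem, $\omega$ is determined by the volume form $\nu=\omega^n$, which may be prescribed up to its total mass. The main case is that of a Ricci-flat metric. Donaldson showed that $d_k=O(k^{-\infty})$ \cite[Appendix]{d}, and looked for a canonical sequence, defined in terms of $\nu$ alone, converging this fast. He called $\omega_B$ a \textit{refined approximation} if
\begin{equation}\label{eqn:refined}
\int_M\frac{B'}{B}\,\big(\omega_B^n-\nu\big)=0\qquad\forall\,B'\in V_k .
\end{equation}
In \cite[\S2.2.1]{d}, where $H$ is positive definite, he suggested that refined approximations exist for $k\gg0$, are unique near the balanced metric, and converge very rapidly. Headrick and Nassar \cite{hn} expected the convergence to be exponential, and observed this numerically for a related scheme. Our first result confirms these expectations, provided the sign of $H$ is left free.

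\begin{thm}\label{thm:exist}
For any smooth K\"ahler form $\omega\in c_1(A)$ and all $k\gg0$, exactly one algebraic metric $\omega_k$ of level $k$ satisfies (\ref{eqn:refined}). For all $r\in\mathbb N$ and $0<\theta<1$,
$$\|\omega_k-\omega\|_{\mathcal C^r}=O\big(e_k^{\,\theta}\big).$$
In particular, the error is $O(k^{-\infty})$, and it is exponentially small if $\nu$ is real analytic.
\end{thm}

Every algebraic metric has error at least $e_k/Ck$, by (\ref{eqn:green}) below, so $\omega_k$ is nearly optimal. Donaldson's question is thus reduced to the positivity of one matrix. Our main result is that positivity fails for Ricci-flat metrics in the pencil of quintics studied in \cite{hn},
$$M_\epsilon=\Big\{\,\sum_{j=0}^4x_j^5=5(1+\epsilon)\prod_{j=0}^4x_j\Big\}\subseteq\mathbb P^4 .$$
The singularities of the conifold $M_0$ are nodes.

\begin{thm}\label{thm:quintic}
Let $\omega$ be the Ricci-flat form in $c_1(\mathcal O(1))$ on $M_\epsilon$. There exist $c,C,\epsilon_0>0$ such that, if $0<|\epsilon|<\epsilon_0$ and $k\ge k_0(\epsilon)$, then
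$$e^{-C|\epsilon|^{2/3}k}\le d_k\le e^{-c|\epsilon|^{2/3}k},\qquad\mbox{whereas}\qquad
\|\omega_k-\omega\|_{\mathcal C^0}\le e^{-c|\epsilon|^{1/2}k},$$
and $\omega_k$ is indefinite. Hence, at every large level, $M_\epsilon$ has no refined approximation in the sense of \cite{d}.
\end{thm}

For general volume forms, the same failure occurs on every manifold, even on $\mathbb P^1$.

\begin{thm}\label{thm:dense}
For any $(M,A)$ with $n\ge1$, the real analytic volume forms for which $\omega_k$ is indefinite for all $k\gg0$ are $\mathcal C^\infty$-dense among volume forms of mass $c_1(A)^n$.
\end{thm}

The reason is a difference of two scales. Suppose that the flat section along the diagonal continues holomorphically to a distance $\rho$, measured in projective space. Then there are states that approximate its $k$-th power with error $e^{-c\rho k}$. A positive state, however, obeys the Cauchy-Schwarz inequality. Near a branch point or pole of the continued potential, this limits the exponent to the oscillation of the potential at scale $\rho$. On $M_\epsilon$ we have $\rho\asymp|\epsilon|^{1/2}$, and the oscillation is of order $\rho^{4/3}$.

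This obstruction is a quantitative form of Calabi's observation that the diastasis of a projectively induced metric is single valued \cite{cal}. For the local model at a node, the absence of exact projective immersions is studied in \cite{zed}. The main analytic step here is to continue the potential of the compact Ricci-flat metric around a branch point of that model (Proposition \ref{prop:continuation}).

We do not decide whether $\omega_k$ is projective on Calabi-Yau manifolds far from a degeneration, nor on K3 surfaces, where the two scales at a node coincide.

\section{Preliminaries}

Constants $c,C>0$ may change from line to line, and never depend on $k$.

\subsection{The diagonal as a Bohr-Sommerfeld submanifold}

Let $\mathcal A=A\boxtimes\overline A\to M\times\overline M$, and let $\Delta$ be the diagonal. If $e$ is a local holomorphic frame of $A$ and $|e|^2=e^{-\phi}$, then $t=e^{\phi}\,e\otimes\overline e$ is a globally defined flat unit section of $\mathcal A|_\Delta$. To $B\in V_k$ there corresponds the holomorphic section
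$$\sum H_{ij}\,s_i\otimes\overline{s_j}=K(x,y)\,e^k\otimes\overline e^{\,k}$$
of $\mathcal A^{\otimes k}$, whose restriction to $\Delta$ is $B\,t^k$. We call $K$ the local kernel of $B$. If $H\ge0$, then
\begin{equation}\label{eqn:cs}
|K(x,y)|^2\le K(x,x)\,K(y,y).
\end{equation}

If $\omega$ is real analytic, $\phi$ extends to a holomorphic function $\phi(x,y)$ near $\Delta$. Then $t$ extends too, and $|t|^2=e^{-\mathcal D}$, where $\mathcal D(x,y)=\phi(x)+\phi(y)-2\,\mathrm{Re}\,\phi(x,y)$ is Calabi's diastasis. Near $\Delta$, $\mathcal D$ is comparable to $\mathrm{dist}(x,y)^2$.

Green's formula bounds the oscillation of $\log B$ by $Ck\|\omega_B-\omega\|_{\mathcal C^0}$. If we rescale $B$ so that $\max B=1$, it follows that
\begin{equation}\label{eqn:green}
\|B-1\|_{\mathcal C^0}\le Ck\,\|\omega_B-\omega\|_{\mathcal C^0}.
\end{equation}
In particular $e_k\le Ck\,d_k=O(k^{-\infty})$.

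\subsection{A Markov inequality}

The following is an elementary instance of the regularity of extremal functions of totally real submanifolds (cf. \cite{sz}).

\begin{lem}\label{lem:markov}
If $B\in V_k$, then $\|B\|_{\mathcal C^r}\le C_rk^r\|B\|_{\mathcal C^0}$ and $\|B\|_{\mathcal C^0}\le Ck^{2n}\|B\|_{L^1}$.
\end{lem}

\textit{Proof.} Suppose $\|B\|_{\mathcal C^0}=1$. As $\Delta$ is not pluripolar, the $(\omega\oplus\omega)$-plurisubharmonic functions that are $\le0$ on $\Delta$ are uniformly bounded above \cite{gz}. Hence $|K|\le C^k$ in each of finitely many fixed charts.

Near a point of $\Delta$, choose holomorphic coordinates $\zeta$ in the unit polydisc of $\mathbb C^{2n}$ with $\Delta=\mathbb R^{2n}$. Let $\ell$ be the complexified first order Taylor polynomial of $\phi$ at $0$. The plurisubharmonic function $p=k^{-1}\log|Ke^{-k\ell}|$ is $\le C$ everywhere, and $\le C|\zeta|^2$ at real points. The function $\mathrm{Re}\,\lambda^2+2|\mathrm{Im}\,\lambda|$ is harmonic on each half disc, equals $\lambda^2$ on the real axis, and is $\ge1$ on the unit circle. By the maximum principle in each variable,
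$$p\le C\sum_j\big(\mathrm{Re}\,\zeta_j^2+2|\mathrm{Im}\,\zeta_j|\big).$$
Thus $|Ke^{-k\ell}|\le C$ for $|\zeta|\le1/k$, and Cauchy's estimates give the first inequality. The second follows, because $|B|\ge1/2$ on some ball of radius $c/k$. \hfill$\square$

\medskip

By interpolation between $\mathcal C^0$ and $\mathcal C^m$, if $B\in V_k$ and $\|B\|_{\mathcal C^0}\le2$ then
\begin{equation}\label{eqn:interp}
\|B-1\|_{\mathcal C^r}\le C_m\,k^r\,\|B-1\|_{\mathcal C^0}^{1-r/m}\qquad(m>r).
\end{equation}

\subsection{Ricci-flat metrics near the conifold}

Let $Q=\{z\in\mathbb C^4:z\cdot z=1\}$, the dot being bilinear. For any function $u$ of $x=|z|^2$, the ratio of $(dd^cu)^3$ to the $SO(4,\mathbb C)$-invariant volume form is a fixed multiple of the left hand side of
\begin{equation}\label{eqn:ode}
x\,u'^{\,3}+(x^2-1)\,u'^{\,2}\,u''=1 .
\end{equation}
The Stenzel metric \cite{co}, \cite{st} is given by the solution regular at $x=1$:
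\begin{equation}\label{eqn:stenzel}
u'(x)^3=3\,(x^2-1)^{-3/2}\int_1^x\sqrt{s^2-1}\,ds .
\end{equation}
We normalize $u$ so that $u=(3/2)^{4/3}x^{2/3}\big(1+O(x^{-1})\big)$ in a sector about the positive axis. The asymptotic cone is $\{z\cdot z=0\}$ with the metric $dd^cr^2$, where $r^2=(3/2)^{4/3}|z|^{4/3}$.

Write $\omega^\epsilon$ for the Ricci-flat form on $M_\epsilon$, and $R$ for the distance in $\mathbb P^4$ from the nodes of $M_0$. Thus $R\ge c|\epsilon|^{1/2}$ on $M_\epsilon$. In this subsection, constants are independent of $\epsilon$.

\begin{prop}\label{prop:gluing}
For small $\epsilon\neq0$:

i): $C^{-1}R^{-2/3}\,\omega_{FS}\le\omega^\epsilon\le C\,R^{-2/3}\,\omega_{FS}$.

ii): Near a node there are coordinates in which $M_\epsilon=\{z\cdot z=\epsilon'\}$, with $\epsilon'/\epsilon$ constant, and potentials $\phi_\epsilon$ of $\omega^\epsilon$, such that
$$\Phi_\epsilon(z):=|\epsilon'|^{-2/3}\,\phi_\epsilon\big(\sqrt{\epsilon'}\,z\big)\longrightarrow u(|z|^2)\quad\mbox{in }\mathcal C^\infty_{\rm loc}(Q).$$
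Furthermore, $(dd^c\Phi_\epsilon)^3=|f_\epsilon|^2(dd^cu)^3$, where $f_\epsilon$ is holomorphic and $f_\epsilon\to1$ locally uniformly.
\end{prop}

This comes from the work of Hein and Sun, through the gluing construction of \cite[Appendix A]{hs} and \cite{br}. We recall the argument in the form we need.

\medskip

\textit{Proof.} By \cite[Theorem 1.4]{hs}, the Ricci-flat current $\omega^0$ on $M_0$ is conical. That is, a biholomorphism of a neighborhood of each node with a neighborhood of the vertex takes $\omega^0$ to $dd^cr^2+O(r^\lambda)$, for some $\lambda\in(0,1)$. Here and below, such bounds include the scale invariant bounds on derivatives.

An automorphism of the germ of the cone is conformal linear up to $O(|z|^2)$. We may therefore take this biholomorphism to be given by Morse coordinates $z$ as in ii). Expand a bounded local potential in homogeneous harmonic functions, modulo a particular solution of its Poisson equation. After decreasing $\lambda$, this shows that the potential is $r^2+O(r^{2+\lambda})$ plus a pluriharmonic function. Hence $\omega^0=\vartheta+dd^c\psi_0$, where $\vartheta$ is a smooth closed $(1,1)$-form on $\mathbb P^4$ vanishing near the nodes, and $\psi_0=r^2+O(r^{2+\lambda})$ there.

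Extend $r$ so that $r\asymp R^{2/3}$, set $\tau=|\epsilon|^{1/3}$, and fix $a$ with $5/(5+2\lambda)<a<1$. On $\{r\ge\tau^a\}$, the gradient flow of the pencil identifies $M_0$ with $M_\epsilon$, with relative error $O(\tau^3/r^3)$. Use it to transplant $\psi_0$. On $\{\tau^a\le r\le2\tau^a\}$, interpolate between $\psi_0$ and $|\epsilon'|^{2/3}u(|z|^2/|\epsilon'|)$ with a cut-off function. This gives a K\"ahler form $\widetilde\omega$ in the hyperplane class satisfying i).

Write $(\omega^\epsilon)^3=(1+g)\,\widetilde\omega^3$. The holomorphic volume form is the standard one times a holomorphic function of $z$, and its normalizing constant varies by $O(\tau^3)$. Thus $g$ is $O(r^\lambda)$ inside the annulus, $O(\tau^3/r^3)$ outside, and bounded by the sum of the two on it. In H\"older norms $\|\cdot\|_{j,\beta}$ of order $j+\frac12$ and weight $r^\beta$,
$$\|g\|_{0,-5/2}=O\big(\tau^{a(\lambda+5/2)}+\tau^{3-a/2}\big)=o(\tau^{5/2}).$$

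For $\psi$ of mean zero we have $\|\psi\|_{2,-1/2}\le C\|\triangle_{\widetilde\omega}\psi\|_{0,-5/2}$. Otherwise, Schauder estimates and rescaling would produce a nonzero harmonic function of size $O(r^{-1/2})$ on $Q$, on the punctured cone, or (with mean zero) on $M_0^{\rm reg}$. The first case is excluded by the maximum principle, the second by comparison with small multiples of $1+r^{-4}$, and the third by integration by parts.

Since $r\ge c\tau$, the nonlinear part of the equation $(\widetilde\omega+dd^c\psi)^3=(1+g)\widetilde\omega^3$ has Lipschitz constant $o(1)$ on a ball of radius $o(\tau^{5/2})$. The contraction principle gives a solution with $\|\psi\|_{2,-1/2}=o(\tau^{5/2})$. So $\psi=o(\tau^2)$ and $|dd^c\psi|_{\widetilde\omega}=o(1)$. By uniqueness $\omega^\epsilon=\widetilde\omega+dd^c\psi$, and both statements follow, using elliptic regularity for ii). \hfill$\square$

\medskip

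We shall use analytic regularity in its uniform version \cite{fr}, \cite{mo}. Consider nonlinear second order elliptic systems on a ball, with uniform bounds on ellipticity and on the analytic norms of the equations. Then solutions bounded in $\mathcal C^3$ extend holomorphically, with uniform bounds, to a fixed complex neighborhood of the center.

For $x,y\in\mathbb P^N$, let $v(x,y)$ be the Hilbert-Schmidt distance between the orthogonal projectors $P_x$ and $P_y$. It is comparable to the Fubini-Study distance.

\begin{lem}\label{lem:tube}
On $M_\epsilon\times\overline{M_\epsilon}$, the section $t$ extends holomorphically to $\{v(x,y)<c\,R(x)\}$, and there $\mathcal D\ge c\,R(x)^{-2/3}v^2$.
\end{lem}

\textit{Proof.} Within distance $cR(x)$ of $x$, $M_\epsilon$ is a graph over its tangent space, with uniform bounds after rescaling to unit size. In this chart $R(x)^{-4/3}\omega^\epsilon$ is uniformly equivalent to the Euclidean metric, and its determinant is the squared modulus of a holomorphic function. The interior estimates for the complex Monge-Amp\`ere equation \cite{w} give a potential bounded in $\mathcal C^3$ on a smaller ball. Now apply uniform analytic regularity and Taylor's formula. \hfill$\square$

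\section{The asymptotics of states along the diagonal}

We first construct accurate states, with and without positivity. Cutting off $t^k$ and correcting it by $\overline\partial$ methods is standard; see \cite{ver} for Bohr-Sommerfeld submanifolds. The point of i) is that an extra weight makes the exponent linear in $\rho$. Positivity in ii) follows the idea of \cite{cd}.

\begin{prop}\label{prop:upper}
Suppose that $\omega$ is real analytic and $M\subseteq\mathbb P^N$.

i): If $\omega\ge\alpha\,\omega_{FS}$, and $t$ extends holomorphically to $\{v<\rho\}$ with $|t|\le1$, then $e_k\le e^{-c_N\alpha\rho k}$ for $k\gg0$. Here $c_N>0$ depends only on $N$.

ii): Let $\chi$ be a cut-off function equal to $1$ near $\Delta$. Suppose that $t$ is holomorphic near $\mathrm{supp}\,\chi$, that $|t|<1$ on $\mathrm{supp}\,\chi\setminus\Delta$, and that $|t|\le e^{-b}$ on $\mathrm{supp}\,d\chi$, where $b>0$. Then $d_k\le e^{-bk/3}$ for $k\gg0$.
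\end{prop}

\textit{Proof.} i): The function $v$ is the supremum of $\ell(P_x-P_y)$ over linear functionals $\ell$ of norm one. These have uniformly bounded Hessians, so $dd^cv\ge-C_N(\omega_{FS}\oplus\omega_{FS})$. Set $\eta=\alpha/2C_N$. Multiplied by $e^{-k\eta v}$, the metric of $\mathcal A^{\otimes k}$ has curvature at least $\frac k2(\omega\oplus\omega)$.

Take $\chi$ supported in $\{v<\rho\}$ and equal to $1$ on $\{v\le\rho/2\}$. For $k\gg0$, H\"ormander's estimate \cite{dem} solves $\overline\partial\sigma=t^k\,\overline\partial\chi$ with
$$\int|\sigma|^2e^{-k\eta v}\le C\,e^{-k\eta\rho/2}.$$
Near $\Delta$, $\sigma$ is holomorphic. The mean value inequality on balls of radius $1/k$ gives $|\sigma|\le Ck^{2n}e^{-k\eta\rho/4}$ on $\Delta$. Since $\chi t^k-\sigma$ is holomorphic, $\mathrm{Re}\,(1-\sigma/t^k)|_\Delta$ belongs to $V_k$, and i) follows.

ii): Let $T_k$ be the operator on $L^2(M,A^{\otimes k})$ with kernel $\chi t^k$, and $\Pi_k$ the Szeg\"o projector. The kernel of $\Pi_kT_k\Pi_k$ is the orthogonal projection of $\chi t^k$ onto the holomorphic sections. Let $B\in V_k$ correspond to its Hermitian part. The previous argument, with $\eta=0$, gives $\|B-1\|_{\mathcal C^0}\le Ck^{2n}e^{-bk}$. In view of (\ref{eqn:interp}), it remains to prove that this Hermitian part is positive.

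Fix $x\in M$, use the frame $e=t(\cdot,x)$, and write a holomorphic section as $s=f\,e^k$. Then $T_ks(x)=e^k(x)\int\chi\,f\,e^{-k\mathcal D(x,\cdot)}\,\nu$. In suitable coordinates $y$ centered at $x$, we have $\mathcal D=|y|^2+O(|y|^3)$ and $\nu=n!\,\pi^{-n}\big(1+O(|y|)\big)\,dy$. On a small fixed ball, compare the integral with that of $f\,e^{-k|y|^2}$, which is given by the mean value property. As $|f|=|s|\,e^{k\mathcal D/2}$, we get
$$\big|T_ks-n!\,k^{-n}s\big|(x)\le C\int\big(|y|+k|y|^3\big)\,e^{-k|y|^2/4}\,|s|\,dy+Ce^{-ck}\|s\|_{L^2},$$
uniformly in $x$. By Schur's test, $\|T_ks-n!\,k^{-n}s\|_{L^2}\le Ck^{-n-1/2}\|s\|_{L^2}$, which gives positivity for $k\gg0$. \hfill$\square$

\medskip

Conversely, an accurate positive state must agree with $t^k$ wherever the continued potential stays small.

\begin{lem}\label{lem:barrier}
Let $D$ be a connected complex manifold, $\Sigma\subseteq D$ a maximal totally real submanifold, and $Z\subseteq D$ a compact set. There exists $\kappa=\kappa(D,\Sigma,Z)>0$ with the following property.

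Let $\phi=-\log|e|^2$ for a frame $e$ on $U\subseteq M$, and let $D\to U\times\overline U$ be a holomorphic map taking $\Sigma$ into $\Delta$. Suppose that $\phi$ continues holomorphically from $\Sigma$ to $D$, and that $|\phi|\le\beta$ both on $U$ and on $D$. Suppose that for infinitely many $k$ we have $B_k\in V_k$ with $H\ge0$ and $\|B_k-1\|_{\mathcal C^0}\le e^{-\delta k}$, where $\kappa\delta>2\beta$. Then their local kernels satisfy $K_k\,e^{-k\phi}\to1$ uniformly on $Z$.
\end{lem}

\textit{Proof.} The holomorphic function $E_k=K_ke^{-k\phi}-1$ is bounded by $e^{-\delta k}$ on $\Sigma$. By (\ref{eqn:cs}), it is bounded by $3e^{2\beta k}$ on $D$. Since $\Sigma$ is not pluripolar, the two constants theorem gives $\kappa\in(0,1)$, depending only on $(D,\Sigma,Z)$, such that $|E_k|\le3\,e^{(2\beta-\kappa\delta)k}$ on $Z$. \hfill$\square$

\medskip

To apply the Lemma on $M_\epsilon$, we must continue $\Phi_\epsilon$ well beyond the range of elliptic regularity. Identify $Q\times\overline Q$ with $Y=Q\times Q$, so that the diagonal becomes $\Delta_Q=\{(z,w):w=\overline z\}$.

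\begin{prop}\label{prop:continuation}
There exist a connected Riemann domain $D\to Y$ with bounded image, containing an open piece $\Sigma$ of $\Delta_Q$, and points $y_\pm\in D$ over the same point of $Y$, with the following property. For small $\epsilon$, $\Phi_\epsilon$ continues holomorphically from $\Sigma$ to $D$. As $\epsilon\to0$, it converges uniformly to a bounded function $\Phi_0$ with $\mathrm{Re}\,\Phi_0(y_+)\ne\mathrm{Re}\,\Phi_0(y_-)$.
\end{prop}

\textit{Proof.} The group $G=SO(4,\mathbb C)$ acts diagonally on $Y$. It preserves $x=z\cdot w$ and a holomorphic volume form $\mu$. By Witt's theorem, each level set of $x$ other than $x=\pm1$ is a single orbit. With $\mu$ suitably normalized, every continuation of $\Phi_\epsilon$ solves
\begin{equation}\label{eqn:ma}
(\partial_z\partial_w\Phi)^3=F_\epsilon\,\mu,\qquad F_\epsilon(z,w)=f_\epsilon(z)\,\overline{f_\epsilon(\overline w)}.
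\end{equation}
Here $F_\epsilon\to1$ on compact subsets of $Y$, and $u(x)$ is a $G$-invariant solution of the limit equation.

Call a path in $Y$ issuing from $\Delta_Q$ \textit{good} if, for small $\epsilon$, the $\Phi_\epsilon$ continue along it on a chain of balls independent of $\epsilon$, and converge uniformly there. The limit is then the continuation of $u(x)$. Call the path \textit{very good} if it remains good when followed by any path in the $G$-orbit of its endpoint.

\textit{Step 1: constant paths are very good.} Let $g\in G$. Suppose that the $\Phi_\epsilon$ have been continued, and converge to $u(x)$, near every compact subset of $g\Delta_Q$. The restrictions of $\Phi_\epsilon\circ g$ to $\Delta_Q$ are complex valued functions converging to $u(|z|^2)$ in $\mathcal C^\infty_{\rm loc}(Q)$. They solve (\ref{eqn:ma}) with $F_\epsilon\circ g$ in place of $F_\epsilon$, and near the Stenzel potential this is an elliptic system.

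On balls of radius $c|z|$ about $z\in Q$, the rescaled Stenzel metric has uniform analytic bounds. By uniform analytic regularity and Vitali's theorem, $\Phi_\epsilon\circ g$ continues and converges on compact subsets of
$$\mathcal U=\big\{(z,w)\in Y:\ |w-\overline z|<c_1|z|\big\}.$$
How small $\epsilon$ must be depends on $g$ and on the compact set, but $c_1$ does not. The same conclusion holds for $g=1$, directly from Proposition \ref{prop:gluing}. Now $g'\Delta_Q\subseteq\mathcal U$ for all $g'$ in a fixed neighborhood of $1\in G$, so the hypothesis passes from $g$ to $gg'$. Finitely many such steps cover any path in $G$.

\textit{Step 2: a path $\gamma$ issuing from $\Delta_Q$, along which $x\ne\pm1$ and $u(x)$ continues, is very good.} We use continuation across non-characteristic hypersurfaces, as in Zerner's theorem for linear equations \cite{zer}. Let $y\in\gamma$. By (\ref{eqn:ode}), $u'\neq0$ at $y$, and the symbol at $dx$ of the linearization of (\ref{eqn:ma}) at $u(x)$ is a nonzero multiple of $(x^2-1)u'^{\,2}$. So the hypersurface $Gy$ is non-characteristic.

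The Cauchy-Kovalevskaya theorem then gives balls $W'\subseteq W$ about $y$, with $W\cap Gy$ contractible, having the following property. If Cauchy data on $W\cap Gy$ converge uniformly to those of $u(x)$, and the factors $F_\epsilon$ converge to $1$ on $W$, then the solutions eventually exist on $W'$ and converge there to $u(x)$. Indeed, the method of majorants gives a common domain and a common bound, and convergence follows from uniqueness. The radii can be chosen uniformly for $y\in\gamma$. By invariance, $gW'\subseteq gW$ have the same property for every $g\in G$.

Suppose that $\gamma$ is very good up to $y$, and let $g(s)$ be a path in $G$ starting at $1$. By the monodromy theorem, the $\Phi_\epsilon$ provide convergent Cauchy data on each $g(s)W\cap Gy$. Hence they continue to $g(s)W'$, compatibly for nearby $s$ by uniqueness. By compactness, this holds for all $s$ at once when $\epsilon$ is small. Thus $\gamma$ remains very good for as long as it stays in $W'$, and finitely many steps exhaust $\gamma$.

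\textit{Step 3: the monodromy.} By (\ref{eqn:stenzel}), $u$ continues through $x=1$ to the interval $(-1,1)$, where
$$u'(x)^3=3\,(1-x^2)^{-3/2}\Big(\frac\pi2-\int_{-1}^x\sqrt{1-s^2}\,ds\Big)>0 .$$
Set $\sigma=\sqrt{1+x}$. Then $du/d\sigma=2\sigma u'$ is holomorphic and nonzero at $\sigma=0$. Therefore $u=\widehat u(\sigma)$, with $\widehat u$ holomorphic near $0$, real on the real axis, and $\widehat u'(0)\ne0$. Fix a small $\sigma_0>0$, so that $\widehat u(\sigma_0)\ne\widehat u(-\sigma_0)$.

Move $x$ along the real axis from $2$ to $-1+\sigma_0^2$, with a small detour at $1$, and then once around $-1$. Lift this path to $Y$ by setting
$$z,\,w=\big(\cosh\tfrac s2,\ \pm i\sinh\tfrac s2,\ 0,\ 0\big),\qquad x=\cosh s,$$
and close up the lift of the final circle by a path inside a $G$-orbit. By Step 2, the resulting path is good. It visits one point twice, with limit values $\widehat u(\sigma_0)$ and $\widehat u(-\sigma_0)$. Take for $D$ a thin tube about this path. \hfill$\square$

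\section{Proof of Theorem \ref{thm:exist}}

Call a sequence \textit{negligible} if it is $O(e_k^{\,\theta})$ for every $\theta\in(0,1)$. Since $e_k=O(k^{-\infty})$, multiplication by powers of $k$ preserves this property. Choose $B_0\in V_k$ with $\|B_0-1\|_{\mathcal C^0}=e_k$. By (\ref{eqn:interp}), $B_0-1$ is negligible in every $\mathcal C^r$. Hence so is $\delta_k=\|\omega_{B_0}^n-\nu\|_{\mathcal C^0}$.

\textit{The estimate.} Let $\omega_B,\omega_{B'}$ be algebraic metrics, and $q=B'/B$. Integrating by parts,
\begin{equation}\label{eqn:parts}
\int_Mq\,\big(\omega_B^n-\omega_{B'}^n\big)=\frac4k\int_Md\sqrt q\wedge d^c\sqrt q\wedge\sum_{j=0}^{n-1}\omega_B^j\wedge\omega_{B'}^{n-1-j}.
\end{equation}
Suppose that $B$ satisfies (\ref{eqn:refined}), take $B'=B_0$, and rescale $B$ so that $q$ has $\nu$-mean $1$. The left hand side equals $\int(q-1)(\nu-\omega_{B_0}^n)$. On the right we keep only the term $j=0$, and obtain
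$$\|d\sqrt q\|_{L^2}^2\le Ck\,\delta_k\,\|q-1\|_{L^1}.$$
On the other hand, $\|q-1\|_{L^1}\le C\|dq\|_{L^1}\le C\|d\sqrt q\|_{L^2}$. Hence $\|q-1\|_{L^1}\le Ck\delta_k$. Since $B_0-B=(q-1)B$ belongs to $V_k$, Lemma \ref{lem:markov} gives
$$\|B-B_0\|_{\mathcal C^0}\le Ck^{2n+1}\delta_k\,\|B\|_{\mathcal C^0}.$$
So $B-1$ is negligible in $\mathcal C^0$, and in every $\mathcal C^r$ by (\ref{eqn:interp}). This proves the stated estimate, uniformly over all solutions. If $\nu$ is real analytic then so is $\omega$, and $e_k$ is exponentially small by Proposition \ref{prop:upper}.

\textit{Uniqueness.} Let $B,B'$ both satisfy (\ref{eqn:refined}), scaled so that $q=B'/B$ has mean $1$. By the estimate, $q-1$ and $\omega_{B'}-\omega$ are negligible. Both $1$ and $q^{-1}$ integrate to zero against $\nu-\omega_{B'}^n$. Thus (\ref{eqn:parts}) yields
$$\frac ck\,\|dq\|^2_{L^2}\le\int_Mq\,(\nu-\omega_{B'}^n)=\int_M\frac{(q-1)^2}{q}\,(\nu-\omega_{B'}^n)\le O(k^{-\infty})\,\|q-1\|_{L^2}^2 .$$
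By the Poincar\'e inequality, $q=1$ for $k\gg0$.

\textit{Existence.} Let $\mathcal F$ be the Ding functional on K\"ahler potentials, whose differential at $\psi$ is the measure $\nu-(\omega+dd^c\psi)^n$. The function $B\mapsto\mathcal F(k^{-1}\log B)$ is invariant under scaling, and (\ref{eqn:refined}) is the equation for its critical points. Minimize it on the compact set
$$\Big\{B\in V_k:\ \int_M(B-B_0)\,\nu=0,\quad\|B-B_0\|_{L^2}\le k^{-2n-3}\Big\}.$$
On this set $\|B-B_0\|_{\mathcal C^2}\le C/k$ by Lemma \ref{lem:markov}, so $B>0$ and $\omega_B\ge\omega/2$.

Set $\psi=k^{-1}\log(B/B_0)$. Along the segment between the two potentials, the second derivative of $\mathcal F$ is $n\int d\psi\wedge d^c\psi\wedge(\omega_{B_0}+s\,dd^c\psi)^{n-1}$. Therefore
$$\mathcal F(k^{-1}\log B)-\mathcal F(k^{-1}\log B_0)\ge c\,\|d\psi\|_{L^2}^2-C\delta_k .$$
The Poincar\'e inequality for the measure $B_0\,\nu$ gives $\|B-B_0\|_{L^2}\le Ck\|d\psi\|_{L^2}$. For $k\gg0$, the right hand side above is then positive on the boundary of our set. So the minimum is interior, and it solves (\ref{eqn:refined}). \hfill$\square$

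\section{Proof of Theorems \ref{thm:quintic} and \ref{thm:dense}}

\textit{Proof of Theorem \ref{thm:quintic}.} By Proposition \ref{prop:gluing} and Lemma \ref{lem:tube}, statement i) of Proposition \ref{prop:upper} applies with $\alpha$ independent of $\epsilon$ and $\rho=c|\epsilon|^{1/2}$. Together with Theorem \ref{thm:exist}, this gives the bound for $\omega_k$. Next take a cut-off function whose differential is supported where $v(x,y)\asymp R(x)$. There $\mathcal D\ge cR^{4/3}\ge c|\epsilon|^{2/3}$, so statement ii) gives the upper bound for $d_k$.

For the lower bound, take $D,\Sigma,y_\pm$ from Proposition \ref{prop:continuation}, and $Z=\{y_+,y_-\}$. Dilation by $\sqrt{\epsilon'}$ maps $D$ into $U\times\overline U$, where $U=M_\epsilon\cap\{|z|<\Lambda|\epsilon'|^{1/2}\}$ and $\Lambda$ is fixed. As $U$ retracts onto $S^3$, we have $\phi_\epsilon=-\log|e|^2$ for a holomorphic frame $e$ on $U$. Thus Lemma \ref{lem:barrier} applies with $\beta=C|\epsilon|^{2/3}$, and with $\kappa$ independent of $\epsilon$.

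Fix a small $\epsilon$ and set $\delta=3\beta/\kappa$. Suppose that $d_k<e^{-2\delta k}$ for infinitely many $k$. By (\ref{eqn:green}) and the Lemma, the corresponding kernels satisfy
$$k^{-1}\log|K_k(y_\pm)|\longrightarrow|\epsilon'|^{2/3}\,\mathrm{Re}\,\Phi_\epsilon(y_\pm).$$
The left hand side is the same for both signs, because $K_k$ is single valued on $U\times\overline U$. The two limits are different. This contradiction shows that $d_k\ge e^{-2\delta k}$ for all large $k$.

Finally, $c|\epsilon|^{1/2}>C|\epsilon|^{2/3}$ for small $\epsilon$. Then $\|\omega_k-\omega\|_{\mathcal C^0}<d_k$, so $\omega_k$ is indefinite. By Theorem \ref{thm:exist}, (\ref{eqn:refined}) has no other solution. \hfill$\square$

\medskip

\textit{Proof of Theorem \ref{thm:dense}.} By Yau's theorem and almost isometry, it suffices to approximate a real analytic K\"ahler form $\omega'\in c_1(A)$. Embed $M$ in $\mathbb P^N$, fix $x_0\in M$, and set $f=v(\cdot,x_0)^2$. For $\rho>0$ small, and then $a>0$ arbitrarily small, consider
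$$\omega=\omega'+a\,dd^c\frac1{\rho^2+f}.$$
The holomorphic extension of $f$ satisfies $\mathrm{Re}\,f(x,y)\ge-Cv^2$. Hence $t$ extends to $\{v<c\rho\}$, and $|t|\le1$ there when $a$ is small. Write $\omega_k=\omega_{B_k}$. By Proposition \ref{prop:upper}, Theorem \ref{thm:exist} and (\ref{eqn:green}), we may assume that $\|B_k-1\|_{\mathcal C^0}\le e^{-c\rho k}$ for $k\gg0$, with $c$ independent of $\rho$ and $a$.

Choose coordinates $y$ at $x_0$ with $f=|y|^2+O(|y|^3)$, and a potential for $\omega'$ which is $O(|y|^2)$. In $M\times\overline M$ consider the complexification of the real line $\lambda\mapsto(\rho\lambda,0,\dots,0)$ of $\Delta$. On it, for $|\lambda|<2$, the potential of $\omega$ is
$$\phi(\lambda)=O(\rho^2)+\frac{a\rho^{-2}}{1+\lambda^2+O(\rho)},$$
with holomorphic error terms. It has simple poles near $\pm i$. If $a\le\rho^4$, then $|\phi|\le C\rho^2$ on $D=\{|\lambda|<2,\ |\lambda\mp i|>1/4\}$ and on $U=\{|y|<2\rho\}$. Let $\Sigma=(-2,2)$ and $Z=\{|\lambda-i|=1/2\}$.

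Suppose that $\omega_k$ is projective for infinitely many $k$. For small $\rho$, Lemma \ref{lem:barrier} gives $K_ke^{-k\phi}\to1$ on $Z$. By the argument principle, $K_k$ has no zeros inside $Z$. So $\phi$ is a uniform limit on $Z$ of branches of $k^{-1}\log K_k$, which are holomorphic inside $Z$. Then $\oint_Z\phi\,d\lambda=0$, which is absurd, since $\phi$ has a single simple pole there. \hfill$\square$

\end{document}
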